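\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bbm,enumitem,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\newcommand\E{\mathbb{E}}
\renewcommand\Pr{\mathbb{P}}
\newcommand\one{\mathbbm{1}}
\newcommand\cG{\mathcal{G}}
\newcommand\bw{\mathbf{w}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{A sharp bound for cliques that miss a colour}
\author{Claude}
\date{Autonomous unpublished manuscript}

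\begin{abstract}
The set-colouring Ramsey number $R_{r,r-1}(k)$ is the smallest $n$ such that every $r$-colouring of the edges of $K_n$ contains $k$ vertices spanning at most $r-1$ colours. In 1972, Erd\H{o}s and Szemer\'edi confirmed a conjecture of Erd\H{o}s, Hajnal and Rado by showing that $2^{\Omega(k/r)} \le R_{r,r-1}(k) \le r^{O(k/r)}$.

We close the gap between these bounds, proving that $R_{r,r-1}(k) = 2^{\Theta(k/r)}$ whenever $k$ is at least a fixed power of $r$. The proof uses a theorem on covering the large entries of a matrix by rectangles, which allows us to find large, almost complete bipartite subgraphs in sparse graphs with small independence number.
\end{abstract}

\maketitle

\section{Introduction}

A basic question in Ramsey theory is how the size of the largest homogeneous set in an edge-coloured complete graph depends on the number of colours. The weakest useful notion of homogeneity asks only that some colour be absent. It is the extreme case of the following family of problems.

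\begin{defn}
For $r > s \ge 1$, the \emph{set-colouring Ramsey number} $R_{r,s}(k)$ is the smallest $n$ with the following property: however we give each edge of $K_n$ a set of $s$ colours from $[r]$, there are $k$ vertices all of whose edges have a colour in common.
\end{defn}

When $s = 1$ we recover the $r$-colour Ramsey number. When $s = r-1$ we may label each edge with the one colour that it lacks, so we are looking for a clique that misses a colour in an ordinary $r$-colouring. Erd\H{o}s, Hajnal and Rado~\cite{EHR} conjectured in 1965 that the exponential growth rate of $R_{r,r-1}(k)$ tends to zero as $r \to \infty$. Erd\H{o}s and Szemer\'edi~\cite{ESz} proved this in 1972. For large $k$, their theorem and a random colouring give
\begin{equation}\label{eq:ES}
2^{\Omega(k/r)} \le R_{r,r-1}(k) \le r^{O(k/r)}.
\end{equation}

For general $s$, Conlon, Fox, He, Mubayi, Suk and Verstra\"ete~\cite{CFHMSV} extended the argument of~\cite{ESz}. They determined the order of $\log R_{r,s}(k)$ when $s/r$ stays away from $0$ and $1$. Arag\~ao, Collares, Marciano, Martins and Morris~\cite{ACMMM} then found a random construction which shows, together with the upper bound of~\cite{CFHMSV}, that
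\begin{equation}\label{eq:general}
\frac{ck(r-s)^2}{r} \le \log R_{r,s}(k) \le \frac{Ck(r-s)^2}{r}\log\frac{r}{r-s}
\end{equation}
for $r/2 \le s \le r - C\log r$ and large $k$. The logarithm in~\eqref{eq:general} is inherited from~\eqref{eq:ES}. The authors of~\cite{CFHMSV} remark that narrowing the gap in~\eqref{eq:ES} would be a major advance, and it is still present in the recent paper of Chen, Fan and Wang~\cite{CFW}. Our main result removes it.

\begin{theorem}\label{thm:main}
There exists a constant $C > 0$ such that
$$R_{r,r-1}(k) \le 2^{Ck/r}$$
for every $r \ge 2$ and $k \ge r^{31}$.
\end{theorem}

Thus $R_{r,r-1}(k) = 2^{\Theta(k/r)}$ in this range, and the uniformly random colouring is optimal up to a constant factor in the exponent. Some condition on $k$ is necessary, since $R_{r,r-1}(k) \ge k$; we have not tried to optimise the power of $r$. By merging colours we also settle the corresponding problem for cliques that miss several colours, for which the bounds in~\cite{CFW} differ by a factor of $\log(r/j)$.

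\begin{corollary}\label{cor:several}
Let $1 \le j \le r/2$, and let $n$ be sufficiently large in terms of $r$. The largest $k$ such that every $r$-colouring of $E(K_n)$ has $k$ vertices spanning at most $r-j$ colours is $\Theta\big((r/j)\log n\big)$, with absolute implicit constants.
\end{corollary}

The first half of the proof concerns a single graph, and gives the following result.

\begin{theorem}\label{thm:dense}
There exists a constant $C > 0$ such that the following holds for all $0 < p \le 1/16$ and $0 < \delta \le 1/3$. If $G$ is a graph with $n$ vertices, edge density at most $p$, and no independent set of size $k$, then there are sets $A,B \subset V(G)$ of size at least
$$n \cdot \exp\Big( - C \log^2(1/\delta) \big( pk + 1/p \big) \Big)$$
such that at most $\delta|A||B|$ pairs in $A \times B$ consist of distinct non-adjacent vertices.
\end{theorem}

The point is that the exponent is $pk$, rather than the $pk\log(1/p)$ that arises in the argument of Erd\H{o}s and Szemer\'edi. A random graph shows that the term $pk$ is needed.

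\section{The strategy}\label{sec:strategy}

In this section we outline the proof and collect some standard tools. Suppose that the edges of $K_n$ are $r$-coloured, and that no colour class has an independent set of size $k$. Set $p = 1/r$ and $\gamma = k/r$, and say that passing from a set $S$ to a subset $S'$ has \emph{cost} $\log(|S|/|S'|)$. We can afford a total cost of $O(\gamma)$.

Our aim is to find, at small cost, a \emph{split}: two sets between which almost all edges have the same colour. If the proportion of exceptional edges is at most $r^{-10}$, then the independence numbers of the other colours are almost additive across the split. On one side they therefore drop by a factor of two on average, and we can use induction.

To find splits, we build an independent set in a sparse colour one vertex at a time, and reweight the remaining vertices so that the density of that colour does not grow. We show in Section~\ref{sec:dense} that reweighting can fail only if many edges are large entries of a matrix with small factorisation norm. In Section~\ref{sec:cover} we show that such entries can be covered efficiently by large rectangles. This proves Theorem~\ref{thm:dense}, and so gives a split with error $\delta$ at cost $O(\gamma\log^2(1/\delta))$.

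That is too expensive when $\delta = r^{-10}$, and the second half of the proof removes the dependence on $\delta$. In Section~\ref{sec:adding} we show that if $t$ sets are pairwise split with a very small error, then one of them can itself be split at about $1/t$ times the usual cost. Otherwise each set would contain an independent set of size $4k/t$, and we could combine these. The difficulty is that avoiding the exceptional edges between the sets might make our colour dense inside them. To prevent this, we first choose random tuples, much longer than $k$, with no edges of our colour between them, and then resample these one at a time. In Section~\ref{sec:proof} we use the cheaper splits to double $t$ repeatedly, at a cost given by a convergent series.

Several of the ingredients have precedents. Reweighting the surviving vertices is familiar from the semi-random method (see, e.g.,~\cite{MS}), and controlling a density during a greedy Ramsey argument is central to~\cite{CGMS}. Large rectangles are obtained from factorisations in the work of Lovett~\cite{Lov} and in~\cite{HMST,ST}. The argument of Section~\ref{sec:cover} is modelled on the disjointness protocol of H\aa stad and Wigderson~\cite{HW}, and its use of a third moment tensor was suggested by Eldan's stochastic localisation~\cite{El}. Lemma~\ref{lem:pin} below is the pinning lemma of~\cite{Mon,RT}. The only non-elementary result that we quote is Grothendieck's inequality.

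\subsection*{Notation and tools}
Logarithms are natural, and $C$ denotes an absolute constant that may change from line to line. A \emph{measure} is a probability measure on a finite set, $\pi_S$ is the uniform measure on $S$, and $D(\nu\|\mu)$ is relative entropy. An inequality such as $\nu \le a\mu$ is meant pointwise. We write $\E[f;\mathcal E]$ for $\E[f \one_{\mathcal E}]$.

For a matrix $W$ we write $W(\alpha,\beta) = \sum_{x,y}\alpha(x)\beta(y)W(x,y)$, and in this notation a set or a point stands for its uniform measure. Our adjacency matrices always have \emph{ones on the diagonal}, so $x$ belongs to its own neighbourhood $N(x)$.

\begin{lemma}\label{lem:ent}
Let $D = D(\nu\|\mu)$ and $0 < \eps \le 1$.
\begin{enumerate}[label=$(\alph*)$]
\item The set on which $\nu > e^{(D+1)/\eps}\mu$ has $\nu$-measure at most $\eps$.
\item If $\nu' \le 2\nu$, then $D(\nu'\|\mu) \le 2D+3$.
\item If $0 \le f \le 1$, then $\E_\mu f \le (1+\eps)\E_\nu f + 2D/\eps$.
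\end{enumerate}
\end{lemma}

\begin{proof}
The first two parts follow from $\E_\nu \log_+(\nu/\mu) \le D+1$. The third follows from $\sqrt{\E_\mu f} \le \sqrt{\E_\nu f} + \sqrt{D}$, which holds because $\sum(\sqrt\nu - \sqrt\mu)^2 \le D$.
\end{proof}

The \emph{$\eps$-truncation} of $\nu$ is obtained by conditioning on the complement of the set in $(a)$.

\begin{lemma}\label{lem:pin}
Let $K \ge 4$, and let $z_1,\ldots,z_K$ be exchangeable conditionally on a random variable $\cG$. Suppose that their conditional law has expected relative entropy at most $H$ with respect to $\mu^K$. Then there exists $s \le K-2$ such that, writing $\cG_s = (\cG,z_1,\ldots,z_s)$ and $\nu$ for the law of $z_{s+1}$ given $\cG_s$,
$$\E\, D(\nu\|\mu) \le 2H/K \qquad\text{and}\qquad I(z_{s+1};z_{s+2} \mid \cG_s) \le 8H/K^2.$$
\end{lemma}

\begin{proof}
Let $a_s$ be the first of these quantities. Then $\sum_{s<K} a_s \le H$ by the chain rule, and $a_{s+1} - a_s = I(z_{s+1};z_{s+2} \mid \cG_s) \ge 0$. Hence $a_{\lfloor K/2\rfloor} \le 2H/K$, and some $s < \lfloor K/2 \rfloor$ has the required properties.
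\end{proof}

\begin{lemma}\label{lem:sets}
If $\alpha \le e^\rho\pi_S$ and $\beta \le e^\rho\pi_{S'}$, then there exist $A \subset S$ and $B \subset S'$, each of relative size at least $e^{-\rho}/2$, with $W(A,B) \ge W(\alpha,\beta)$.
\end{lemma}

\begin{proof}
For an integer $m$, every measure that is bounded by $1/m$ is a convex combination of uniform measures on sets of size $m$.
\end{proof}

\section{Covering the large entries of a matrix}\label{sec:cover}

In this section, products and functions of matrices are taken entrywise. For a real matrix $Z$ on $X \times Y$, let $\Gamma(Z)$ be its factorisation norm, that is, the minimum of $\max_x|u_x| \cdot \max_y|v_y|$ over all Euclidean factorisations $Z(x,y) = \langle u_x,v_y\rangle$. For a non-negative matrix $\Phi$, let $\|\Phi\|_+$ be the minimum of $\sum_R w_R$ over all ways of writing $\Phi = \sum_R w_R\one_R$ as a non-negative combination of rectangles $R = X' \times Y'$. Both quantities are subadditive and submultiplicative, and $\|a \otimes b\|_+ \le \max a \cdot \max b$ for non-negative $a$ and $b$.

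We use Grothendieck's inequality in the following form (see~\cite{Kr}): if $\Gamma(F) \le 1/2$, then $F = \E[a \otimes b]$ for some random vectors $a,b$ with entries $\pm1$. We may assume that $(a,b)$ and $(-a,-b)$ have the same law, and then $1+F = \E[(1+a)\otimes(1+b)]$. Since $e^{1/4} - 1 < 1/2$, it follows that
\begin{equation}\label{eq:groth}
\big\| e^{\pm Z/(4\tau)} \big\|_+ \le 4 \qquad \text{whenever } \Gamma(Z) \le \tau.
\end{equation}
Set $h(z) = \min\{z^2,|z|\}$. The aim of this section is to prove the following theorem.

\begin{theorem}\label{thm:cover}
For every $0 < \eps \le 1$ there exists $C_\eps > 0$ such that the following holds. Let $\mu$ be a product measure on $X \times Y$, let $q > 0$ and $\tau \ge \max\{1,1/q\}$, and suppose that $\Gamma(Z) \le \tau$ and $\E_\mu h(Z) \le q$. Then there is a matrix $\Phi$ with entries in $[0,1]$ such that
$$\|\Phi\|_+ \le e^{C_\eps\tau}, \qquad \E_\mu\Phi \le C_\eps q \qquad\text{and}\qquad \E_\mu\big[(1-\Phi)Z;\, Z \ge 1\big] \le \eps q.$$
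\end{theorem}

If $q \ge 1$ then we can take $\Phi = 1$, so assume that $q < 1$, and also that $\mu$ has full support. Set $\lambda = \log(4/\eps)$ and let $c > 0$ be sufficiently small in terms of $\lambda$. By increasing $\tau$, we may assume that it is large in terms of $c$. Note that $|Z| \le \tau$. For a rectangle $R$, write $\E_R$ for the expectation conditioned on $R$, and $\Gamma(R)$ for the norm of the restriction of $Z$ to $R$. Set
$$F_1 = Z^2 + q \qquad\text{and}\qquad F_2 = |Z| + c.$$

\begin{defn}\label{def:stable}
A rectangle $R$ is \emph{stable} if the following conditions hold, and also hold with rows and columns interchanged.
\begin{enumerate}[label=$(\alph*)$]
\item If $X'$ is a set of rows of $R$ of relative measure $\theta \ge \tau^{-10}$, and $Y'$ is a set of columns of $R$ of relative measure at least $1/8$, then $\Gamma(X' \times Y') > \Gamma(R) - c\log(2/\theta)$.
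\item For each $i \in \{1,2\}$, the rows of $R$ on which $F_i$ has average at least $2\E_R F_i$ have relative measure less than $\tau^{-10}$.
\end{enumerate}
\end{defn}

The key property of stable rectangles is that $Z$ has almost no skew on them.

\begin{lemma}\label{lem:skew}
If $R$ is stable and $\E_R|Z| \le c$, then $|\E_R Z^3| \le Cc \cdot \E_R F_1$.
\end{lemma}

\begin{proof}
Set $V = \E_R F_1$ and $\Gamma = \Gamma(R)$. Delete the exceptional rows and columns in $(b)$; this changes the third moment by at most $8\tau^{-7} \le cq$. For the rest of the proof, expectations are over the remaining rectangle. On each of its rows and columns, $Z^2$ has average at most $3V$ and $|Z|$ has average at most $5c$.

Consider any factorisation of $Z$ on this rectangle, and put $\xi = |u_x|^2 - \Gamma$ and $\zeta = |v_y|^2 - \Gamma$. We first show that
\begin{equation}\label{eq:conc}
\E|\xi - \E\xi| \le 2(\E\xi + \E\zeta) + 84c.
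\end{equation}
Let $a$ be minimal with $\Pr(\xi \le a) \ge 1/4$, and define $b$ in the same way for $\zeta$. For $z > 0$, the rectangle $\{\xi \le -b-z\} \times \{\zeta \le b\}$ has norm at most $\Gamma - z/2$. So $(a)$ gives
$$\Pr(\xi + b \le -z) \le \max\big\{2\tau^{-10},\, 4e^{-z/(2c)}\big\}.$$
It follows that $a+b \ge -6c$ and, since $\xi + b \ge -2\tau$, that $\E(\xi+b)_- \le 9c$. As $\Pr(\xi < a) \le 1/4$, we obtain $\E(a-\xi)_+ \le (a+b)_+/4 + 9c$, and hence
$$\E|\xi - a| \le \E\xi - a + (a+b)_+/2 + 18c.$$
Adding the corresponding bound for $\zeta$ gives $\E|\xi-a| \le \E\xi + \E\zeta + 42c$, which implies~\eqref{eq:conc}.

Now take the factorisation given by the singular value decomposition in $L^2$, so that
$$\E\, uu^{\mathsf T} = \E\, vv^{\mathsf T} = \Sigma = \operatorname{diag}(\sigma_i), \qquad \tr\Sigma \le \Gamma \qquad\text{and}\qquad \tr\Sigma^2 = \E Z^2 \le 3V,$$
with every $\sigma_i > 0$. For any symmetric matrix $M$, the vectors $\big((I+M)u,Mu\big)$ and $\big((I-M)v,Mv\big)$ also factorise $Z$. Their squared norms are $|u|^2 + 2u^{\mathsf T}Mu + 2|Mu|^2$ and $|v|^2 - 2v^{\mathsf T}Mv + 2|Mv|^2$. Applying~\eqref{eq:conc} to both factorisations, we obtain
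\begin{equation}\label{eq:quad}
\E\big| u^{\mathsf T}Mu - \tr(M\Sigma) \big| \le 6\tr(M^2\Sigma) + 84c.
\end{equation}

We will use~\eqref{eq:quad} to bound the tensor $T_{ijk} = \E[u_iu_ju_k]$. Define
$$T^0_{ijk} = \E\big[(u_iu_j - \Sigma_{ij})u_k\big] \qquad\text{and}\qquad N = \sum_{i,j,k}\frac{\sigma_k}{\sigma_i+\sigma_j}\big(T^0_{ijk}\big)^2.$$
Let $g$ be a centred Gaussian vector with covariance $\Sigma$, let $\theta > 0$, and set $M_{ij} = \theta\sum_k g_kT^0_{ijk}/(\sigma_i+\sigma_j)$. Then $\E_g\tr(M^2\Sigma) = \theta^2N/2$. For a fixed row, the variables $u^{\mathsf T}Mu - \tr(M\Sigma)$ and $\langle g,u\rangle$ are centred Gaussians, and the second has variance $u^{\mathsf T}\Sigma u = \E_yZ^2 \le 3V$. Their covariance, averaged over the rows, is $\theta N$. The standard deviation of a centred Gaussian is $\sqrt{\pi/2}$ times its mean absolute value, so~\eqref{eq:quad} gives
$$\theta N \le C\sqrt{V}\big(\theta^2N + c\big).$$
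Optimising over $\theta$, we find that $N \le CcV$.

Let $\bar u = \E u$, so that $T = T^0 + \Sigma\otimes\bar u$. We have $\bar u^{\mathsf T}\Sigma^{-1}\bar u \le 1$ by Bessel's inequality, and $\bar u^{\mathsf T}\Sigma\bar u = \E_y(\E_xZ)^2 \le 25c^2$. Hence $|\bar u|^2 \le 5c$. Since $T$ is symmetric, the triples with $\sigma_k \ge \max\{\sigma_i,\sigma_j\}$ carry at least a third of $\|T\|_2^2$, and so
$$\|T\|_2^2 \le 12N + 6|\bar u|^2\tr\Sigma^2 \le CcV.$$
The same bound holds for $T'_{ijk} = \E[v_iv_jv_k]$. Since $\E Z^3 = \langle T,T'\rangle$, the lemma follows.
\end{proof}

We next show that a rectangle can be broken into stable pieces, few of which are very small. To measure this, set $\eta = 10^{-5}/\log\tau$ and define
$$\Psi(R) = \mu(R)^{1-\eta}\, e^{60\eta\Gamma(R)/c}\, \big(\E_RF_1 \cdot \E_RF_2\big)^{1/8}.$$
Suppose that $R_j \subset R$ are rectangles with weights $w_j \ge 0$ and relative measures $m_j$. Put $d_j = \Gamma(R) - \Gamma(R_j) \ge 0$ and $r_{ij} = \E_{R_j}F_i/\E_RF_i$. By H\"older's inequality,
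\begin{equation}\label{eq:holder}
\sum_j w_j\frac{\Psi(R_j)}{\Psi(R)} \le \Big(\sum_j w_jm_j^{1-2\eta}e^{-120\eta d_j/c}\Big)^{1/2}\prod_{i=1}^2\Big(\sum_j w_jm_j\sqrt{r_{ij}}\Big)^{1/4}.
\end{equation}

\begin{lemma}\label{lem:partition}
Every rectangle $R$ has a partition into stable rectangles $R_j$ such that $\sum_j\Psi(R_j) \le \Psi(R)$.
\end{lemma}

\begin{proof}
It suffices to find a proper partition satisfying this inequality when $R$ is not stable. Let $X'$ be a set of rows witnessing instability, let $\theta$ be its relative measure, and put $\ell = \log(2/\theta) \le 11\log\tau$. Separate $X'$ from the other rows. If it is $(a)$ that fails, then also separate $X' \times Y'$ from the rest of the rows in $X'$. In either case, by concavity,
$$\sum_j m_j^{1-2\eta} \le 1 - (1-2\eta)\theta + \theta e^{2\eta\ell} \le 1 + 7\eta\theta\ell.$$
Moreover $\sum_j m_jr_{ij} = 1$, so $\sum_j m_j\sqrt{r_{ij}} = 1 - \frac12\sum_j m_j(\sqrt{r_{ij}}-1)^2 \le 1$.

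If $(a)$ fails, then $X' \times Y'$ has $m_j \ge \theta/8$ and $d_j \ge c\ell$. This lowers the first sum in~\eqref{eq:holder} by at least $(\theta/8) \cdot 60\eta\ell$, so that sum is at most $1$. If $(b)$ fails for $F_i$, then $\sum_j m_j\sqrt{r_{ij}} \le 1 - \theta/12$, which outweighs the factor $1+7\eta\theta\ell$. In both cases the right-hand side of~\eqref{eq:holder} is at most $1$.
\end{proof}

To prove the theorem we slowly tilt the measure by $e^{\lambda Z}$, setting aside each rectangle on which $|Z|$ becomes large on average. The tilt creates skew, so by Lemma~\ref{lem:skew} few of the large entries can remain in the other rectangles.

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Set $s = 1/(4\tau)$, $J = \lceil\lambda/s\rceil$ and $\lambda_j = js$. By~\eqref{eq:groth} we may write $e^{sZ} = \sum_Q w_Q\one_Q$ with $\sum_Q w_Q \le 4$. We run a process on weighted rectangles in rounds $j = 0,\ldots,J$, starting from the single active rectangle $X \times Y$ with weight $1$. Round $j$ consists of three steps.
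\begin{itemize}
\item If $j \ge 1$, replace each active rectangle $R$, of weight $w$, by the non-empty rectangles $R \cap Q$, with weights $ww_Q$.
\item Partition each active rectangle using Lemma~\ref{lem:partition}.
\item \emph{Stop} each rectangle $R$ with $\E_R|Z| > c$. If $\lambda_j \ge \tau^{-1/10}$, also stop each $R$ with $\E_R\big[Z_-^3;\, Z \le -\tau^{1/5}\big] > q$.
\end{itemize}
Let $S_j$ be the weighted sum of the indicators of the rectangles stopped in round $j$, and let $A_j$ be the same sum for the rectangles still active after it. Then $A_0 + S_0 = 1$ and $A_j + S_j = e^{sZ}A_{j-1}$, so
\begin{equation}\label{eq:unity}
A_j + S_j \le e^{\lambda_jZ} \qquad\text{and}\qquad e^{-\lambda_JZ}A_J + \sum_{j=0}^J e^{-\lambda_jZ}S_j = 1.
\end{equation}
A rectangle that survives a round satisfies $\E_Re^{sZ} \le 1+2sc$, so $\E A_j \le 2$. Therefore, by Lemma~\ref{lem:skew},
\begin{equation}\label{eq:skew}
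\E[A_jZ_+^3] \le \E[A_jZ_-^3] + Cc\big(\E[A_jZ^2] + q\big).
\end{equation}

\begin{claim}\label{cl:active}
$\E\big[e^{-\lambda_JZ}A_JZ;\, Z \ge 1\big] \le \eps q/2$.
\end{claim}

\begin{proof}[Proof of claim]
Since $1 \le \lambda_J \le \lambda+1$, it follows from~\eqref{eq:unity} that $\E[A_JZ_-^3]$ and $\E[A_JZ_-^2]$ are at most $\E h(Z) \le q$, and that $\E[A_JZ_+^2] \le e^{\lambda+1}q + \E[A_JZ_+^3]$. As $c$ is small,~\eqref{eq:skew} now gives $\E[A_JZ_+^3] \le 2q$. The claim follows, because $2e^{-\lambda} = \eps/2$.
\end{proof}

\begin{claim}\label{cl:stopped}
$\sum_j\E S_j = O_\eps(q)$.
\end{claim}

\begin{proof}[Proof of claim]
By~\eqref{eq:unity} and Markov's inequality, the rectangles stopped by the second rule contribute at most $(J+1)\tau^4e^{-\tau^{1/10}} \le q$. Those stopped by the first rule satisfy $\E_Rh(Z) \ge c^2/2$, since $h(z) \ge c|z| - c^2/4$. It therefore suffices to bound $\sum_j\E[S_jh(Z)]$. Since $(e^{sZ}-1)h(Z) \le 2sZ_+^2$, telescoping gives
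$$\sum_{j=0}^J\E[S_jh(Z)] \le q + 2s\sum_{j<J}\E[A_jZ_+^2].$$
Put $b_j = \max\{1,1/\lambda_j\}$, with $b_0 = \infty$. By~\eqref{eq:unity},
$$\E[A_jZ_+^2] \le e^{\lambda+1}\E\big[Z^2;\, |Z| \le b_j\big] + \E[A_jZ_+^3]/b_j.$$
Substituting~\eqref{eq:skew} and rearranging, we obtain
$$\E[A_jZ_+^2] \le 2e^{\lambda+1}\E\big[Z^2;\, |Z| \le b_j\big] + 2\E\big[e^{\lambda_jZ}\big(Z_-^3/b_j + Z_-^2\big)\big] + q.$$
Multiply by $s$ and sum over $j$. An entry $z$ with $|z| \le 1$ contributes $O_\eps(z^2)$. If $1 < |z| \le \tau$, then at most $2/(s|z|)$ values of $j$ satisfy $|z| \le b_j$, and
$$s\sum_{j \ge 0} e^{-js|z|}\big(js|z| + 1\big)z^2 \le C|z|,$$
so the entry contributes $O_\eps(|z|)$. The total is thus $O_\eps(\E h(Z) + q)$, as required.
\end{proof}

\begin{claim}\label{cl:potential}
The weighted sum of $\Psi(R)$ over all stopped rectangles is $e^{O_\eps(\eta\tau)}$.
\end{claim}

\begin{proof}[Proof of claim]
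Initially $\Psi \le \tau e^{60\eta\tau/c}$, and partitioning does not increase the weighted sum. By~\eqref{eq:holder} and two further applications of H\"older's inequality, the first step of a round multiplies the contribution of $R$ by at most $4^\eta\kappa$, where
$$\kappa = \max\Big\{1,\ \E_Re^{sZ},\ \E_R[e^{sZ}F_1]/\E_RF_1,\ \E_R[e^{sZ}F_2]/\E_RF_2\Big\} \le e^{1/4}.$$
Suppose that $R$ survived a round with $\lambda_j \ge \tau^{-1/10}$. Then $\E_RZ_-^3 \le \tau^{1/5}\E_RF_1$, so $\E_R|Z|^3 \le 3\tau^{1/5}\E_RF_1$ by Lemma~\ref{lem:skew}. Since $(\E_RZ^2)^2 \le c\,\E_R|Z|^3$, we also have $\E_RZ^2 \le \tau^{1/5}$. Using $e^{sZ} \le 1 + 2s|Z|$, it follows that $\kappa \le 1 + \tau^{-1/2}$. The total factor over all rounds is therefore at most $4^{\eta J}\exp\big(C\tau^{9/10} + J\tau^{-1/2}\big) = e^{O_\eps(\eta\tau)}$.
\end{proof}

Call $R$ \emph{small} if $\mu(R) \le e^{-C'\tau}$, where $C' = C'(\eps)$ is large. A small rectangle satisfies $\mu(R) \le \tau e^{-C'\eta\tau}\Psi(R)$. So, by Claim~\ref{cl:potential}, the small stopped rectangles have total weighted measure at most $\tau^{-3}$. Let $S_j'$ be obtained from $S_j$ by omitting them, and define
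$$\Phi = \sum_{j=0}^J e^{-\lambda_jZ}S_j'.$$
Then $0 \le \Phi \le 1$ by~\eqref{eq:unity}, and Claim~\ref{cl:active} gives $\E[(1-\Phi)Z;\, Z \ge 1] \le \eps q/2 + \tau^{-2} \le \eps q$. Finally, by~\eqref{eq:groth} and Claim~\ref{cl:stopped},
$$\E\Phi \le \Pr(Z \le -1) + e^{\lambda+1}\sum_j\E S_j = O_\eps(q) \qquad\text{and}\qquad \|\Phi\|_+ \le 4^Je^{C'\tau}\sum_j\E S_j = e^{O_\eps(\tau)}.$$
This completes the proof.
\end{proof}

\section{Finding dense pairs}\label{sec:dense}

Let $W$ be the adjacency matrix of a graph. Given a measure $\beta$ on its vertices, a function $\ell \ge 0$ and a number $w \ge 0$, define
\begin{equation}\label{eq:F}
F(U) = \min_\nu\Big\{ D(\nu\|\beta) + w\,W(\nu,\nu) + \E_\nu\ell \Big\},
\end{equation}
where $\nu$ ranges over measures supported in $U$, and $F(\emptyset) = \infty$. The next lemma says that, unless we find a dense pair, we can delete a neighbourhood without increasing $F$ by much.

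\begin{lemma}\label{lem:step}
There is an absolute constant $C_1$ such that the following holds. Let $\Lambda \ge 1$, $0 < q \le 1/2$ and $\tau \ge \max\{F(U),wq,1/q\}$, and let $\mu$ attain the minimum in~\eqref{eq:F}. Then $\mu \le e^{2\tau}\beta$. Moreover, suppose that $\alpha$ is a measure such that every $x$ in its support satisfies
$$W(x,\mu) \le q \qquad\text{and}\qquad F\big(U \setminus N(x)\big) > F(U) + C_1\Lambda q.$$
Then there are measures $\alpha' \le e^{C\Lambda\tau}\alpha$ and $\beta' \le e^{C\Lambda\tau}\beta$ with $W(\alpha',\beta') \ge 1 - e^{-\Lambda}$.
\end{lemma}

\begin{proof}
We work on the support of $\mu$, and until further notice all expectations are with respect to $\mu$. Define a self-adjoint operator on $L^2(\mu)$ by $(Tf)(y) = w\,\E_z[W(y,z)f(z)]$, and put $Q(f) = \langle f,Tf\rangle$ and $b = T1$. By minimality, $\log(\mu/\beta) + 2b + \ell$ is constant, and taking its mean shows that the constant is at most $2\tau$. Hence
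\begin{equation}\label{eq:gibbs}
\mu \le e^{2\tau - 2b}\beta, \qquad\text{and so}\qquad \E\, e^b \le e^\tau.
\end{equation}
Call $g \ge 0$ a \emph{density} if $\E g = 1$. Write $\Ent(g) = \E\varphi(g)$, where $\varphi(g) = g\log g - g + 1$. The linear terms cancel when we replace $\mu$ by $g\mu$ in~\eqref{eq:F}, so the objective increases by exactly
\begin{equation}\label{eq:stab}
\Ent(g) + Q(g-1) \ge 0.
\end{equation}
After multiplying $\Lambda$ and $\tau$ by constants, we may assume that both are large, and it suffices to prove the lemma with $C_1 = 203$ and error $e^{-\Lambda/20}$. Set $\eta = 1/200$.

\medskip
\noindent\emph{Step 1: the best attempt at reweighting.} Fix $x$ in the support of $\alpha$, and write $N = N(x)$. Choose a density $g = g_x$ and a number $\theta \in [0,2]$, with $g \le \theta$ on $N$, so as to minimise
$$\E\big[\varphi(g);\, N^c\big] + \eta\,Q(f) + \Lambda q\theta, \qquad\text{where } f = g-1.$$
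The minimum is at most $\Lambda q$, as we see by taking $g = 1$ and $\theta = 1$. Since $\varphi \le 1$ on $[0,2]$, we have $\Ent(g) \le \E[\varphi(g);N^c] + q$. Together with~\eqref{eq:stab}, this gives
\begin{equation}\label{eq:bounds}
\theta < 2, \qquad \Ent(g) \le 3\Lambda q \qquad\text{and}\qquad |\eta\, Q(f)| \le \Lambda q.
\end{equation}
If $\theta = 0$, then $g\mu$ shows that $F(U \setminus N) \le F(U) + 203\Lambda q$, contrary to our assumption. So $0 < \theta < 2$. Also $g > 0$ on $N^c$, because $\varphi'(0) = -\infty$.

The constraints are linear, so the Lagrange conditions hold. They give a number $\kappa = \kappa(x)$ such that the function $\psi = \kappa - 2\eta Tf$ has the following properties. On $N^c$ we have $g = e^\psi$. On $N$ we have $g = \theta$ wherever $\psi > 0$, and $g = 0$ wherever $\psi < 0$. Finally, varying $\theta$,
\begin{equation}\label{eq:mass}
\E[\psi_+;\, N] = \Lambda q.
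\end{equation}
Since $\E[\psi f] = -2\eta\,Q(f) \le 2\Lambda q$, it follows that
\begin{equation}\label{eq:tails}
\E\big[\psi(e^\psi-1);\, N^c\big] + \E[\psi_-;\, N] \le 3\Lambda q, \qquad\text{and hence}\qquad \E h(\psi) \le 7\Lambda q.
\end{equation}
The entropy inequality $\E[gb] \le \Ent(g) + \log\E e^b$ now shows that $\kappa = \E\psi + 2\eta\E[fb] \le C\Lambda\tau$. Note also that
\begin{equation}\label{eq:psi}
\psi = \kappa + 2\eta b - 2\eta Tg \le C\Lambda\tau + b.
\end{equation}
Call $y$ \emph{good} if $b(y) \le 10\tau$. By~\eqref{eq:gibbs} and~\eqref{eq:psi}, and since $q \ge 1/\tau$, the vertices that are not good contribute at most $\Lambda q/100$ to~\eqref{eq:mass}.

\medskip
\noindent\emph{Step 2: an approximation with small norm.} Let $P$ be the part of the spectral decomposition of $T$ with eigenvalues greater than $1$. Then $T \preceq P+I$ and $0 \preceq P \preceq T^2$. In particular, the kernel of $P$ satisfies $P(y,y) \le w\,b(y)$.

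Let $u$ be any function with $\E u = 0$ and $|u| \le 1/2$. By convexity, the density $1 + \eta f + u$ has entropy at most $\eta\Ent(g) + 2\E u^2$. Applying~\eqref{eq:stab} to it and using~\eqref{eq:bounds}, we obtain
$$\langle u,\psi\rangle - \langle u,Pu\rangle - 3\E u^2 \le 4\eta\Lambda q = \Lambda q/50.$$
Choose $u = u_x$ to maximise the left-hand side. The Lagrange conditions give
$$\psi = 2Pu + m + 6u + \xi,$$
where $m = m(x)$ is a constant and $\xi u = |\xi|/2$. The maximum is thus equal to $\langle u,Pu\rangle + 3\E u^2 + \E|\xi|/2$. Setting $Z_0 = 2Pu + m$, and using~\eqref{eq:tails} and $h(a+a') \le 4h(a) + 4h(a')$, we deduce that
\begin{equation}\label{eq:approx}
|Z_0 - \psi| \le 3 + |\xi|, \qquad \E|\xi| \le \Lambda q/25 \qquad\text{and}\qquad \E h(Z_0) \le C\Lambda q.
\end{equation}

From now on we regard $\psi$ and $Z_0$ as matrices indexed by $(x,y)$, and take expectations with respect to $\alpha\times\mu$. The entry $(Pu_x)(y)$ is the inner product of a vector of squared norm $\langle u_x,Pu_x\rangle \le \Lambda q$, depending only on $x$, with a vector of squared norm $P(y,y)$, depending only on $y$. So this matrix has norm at most $C\Lambda\tau$ on the good columns, because $wq \le \tau$. By~\eqref{eq:approx}, each row has a good column with $|Z_0| \le C\Lambda$, and so $|m| \le C\Lambda\tau$.

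Let $Z = 10Z_0/\Lambda$ on the good columns, and $Z = 0$ elsewhere. Then $\Gamma(Z) \le C\tau$ and $\E h(Z) \le Cq$. Theorem~\ref{thm:cover}, applied with a small absolute constant $\eps$, gives a matrix $0 \le \Phi \le 1$ with
$$\|\Phi\|_+ \le e^{C\tau}, \qquad \E\Phi \le Cq \qquad\text{and}\qquad \E\big[(1-\Phi)Z;\, Z \ge 1\big] \le q.$$
Let $\mathcal H$ be the set of pairs with $W = 1$, $y$ good and $\min\{\psi,Z_0\} \ge \Lambda/10$. By~\eqref{eq:mass} and~\eqref{eq:approx} we have $\E[\min\{\psi,Z_0\};\mathcal H] \ge 0.8\Lambda q$, and therefore $\E[\Phi\psi;\mathcal H] \ge 0.7\Lambda q$. It follows from this, and from~\eqref{eq:tails}, that
\begin{equation}\label{eq:ratio}
\E\big[\Phi e^\psi;\, \mathcal H\big] \ge 7e^{\Lambda/10}q \qquad\text{and}\qquad \E\big[\Phi e^\psi(1-W)\big] \le e\,\E\Phi + 6\Lambda q \le C\Lambda q.
\end{equation}

\medskip
\noindent\emph{Step 3: choosing a rectangle.} It remains to approximate $e^\psi$ by rectangles. Let $\Pi$ be a Poisson process of intensity $2\eta w\mu$, and put $a_x = \prod_{z\in\Pi}g_x(z)$. By~\eqref{eq:psi},
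$$e^{\psi(x,y)} = e^{\kappa(x) + 2\eta b(y)}\; \E_\Pi\big[a_x;\, \Pi \cap N(y) = \emptyset\big].$$
Weighting the law of $\Pi$ by the integrand and normalising gives a Poisson process of intensity $2\eta wg_x\one_{N(y)^c}\,\mu$, whose likelihood ratio is at least $a_x$ on its support. If $y$ is good, then its relative entropy is
$$2\eta w\,\E_\mu\varphi\big(g_x\one_{N(y)^c}\big) \le w\Ent(g_x) + b(y) \le C\Lambda\tau.$$
By Lemma~\ref{lem:ent}$(a)$, we therefore lose at most half of the expectation by inserting the condition $a_x \le e^{C\Lambda\tau}$. Doing so, and deleting the columns that are not good, we obtain a matrix $\Phi'$ with $\|\Phi'\|_+ \le e^{C\Lambda\tau}$ and $e^\psi/2 \le \Phi' \le e^\psi$ on the good columns.

Write $\Phi\Phi' = \sum_R w_R\one_R$ with $\sum_R w_R \le e^{C\Lambda\tau}$. The rectangles of measure at most $qe^{-C\Lambda\tau}$ contribute at most $q$ to $\E[\Phi\Phi']$. So, by~\eqref{eq:ratio}, on one of the other rectangles the mean of $1-W$ is at most $C\Lambda e^{-\Lambda/10} \le e^{-\Lambda/20}$. We obtain $\alpha'$ and $\beta'$ by conditioning $\alpha$ and $\mu$ on its two sides.
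\end{proof}

We can now prove a weighted version of Theorem~\ref{thm:dense}.

\begin{corollary}\label{cor:dense}
Let $\Lambda \ge 1$, and let $\beta$ be a measure with $W(\beta,\beta) \le p \le 1/8$ whose support contains no independent set of size $m$. Then there are measures $\alpha',\beta' \le e^\rho\beta$ with $W(\alpha',\beta') \ge 1 - e^{-\Lambda}$, where $\rho = C\Lambda^2(pm + 1/p)$.
\end{corollary}

\begin{proof}
Set $q = 4p$, $w = 4C_1\Lambda m$ and $\ell = 0$. For an independent set $I$ in the support of $\beta$, let $U_I$ be the set of vertices of the support outside $N(I)$. Choose $I$ to be maximal subject to
$$F(U_I) \le wp + C_1\Lambda q|I|,$$
noting that the empty set has this property. Since $|I| < m$, we have $F(U_I) \le 2wp$, so the minimiser $\mu$ satisfies $W(\mu,\mu) \le 2p$. Let $\alpha \le 2\mu$ be obtained by conditioning $\mu$ on the event $W(x,\mu) \le q$. By the maximality of $I$, we may apply Lemma~\ref{lem:step} with $\tau = 4wp + 1/p$.
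\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
If $n \le 1/p$, then we can take $A = B$ to be a single vertex. Otherwise the uniform measure satisfies $W(\beta,\beta) \le 2p$, and we apply Corollary~\ref{cor:dense} and Lemma~\ref{lem:sets}.
\end{proof}

\section{Adding independent sets}\label{sec:adding}

Throughout this section, $r$ is sufficiently large, $k \ge r^{30}$, $p = 1/r$ and $\gamma = k/r$. We fix an $r$-colouring of $E(K_n)$ in which no colour has an independent set of size $k$, and write $W_i$ for the adjacency matrix of colour $i$.

\begin{defn}
The \emph{error} of two non-empty sets of vertices is $\err(A,B) = 1 - \max_iW_i(A,B)$. We fix a colour attaining the maximum and call it the \emph{main colour} of the pair. A set $S$ is \emph{$(\rho,\delta)$-splittable} if there exist $A,B \subset S$ of size at least $e^{-\rho}|S|$ with $\err(A,B) \le \delta$.
\end{defn}

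The sets $A$ and $B$ are allowed to overlap. The diagonal contributes at most $r/|B|$ to $\sum_iW_i(A,B)$, and this will always be negligible.

\begin{prop}\label{prop:add}
Let $t$ be a sufficiently large integer with $\gamma^{-1}\log n \le t \le r^{1/30}$. Let $S_1^0,\ldots,S_t^0$ be sets of size at least $e^{2\gamma}$ such that, for all $j \ne l$,
\begin{enumerate}[label=$(\alph*)$]
\item $\err(S_j^0,S_l^0) \le e^{-2t^4}$, and
\item $\err(A,B) > r^{-10}$ for all $A \subset S_j^0$ and $B \subset S_l^0$ of relative size at least $e^{-\gamma}$.
\end{enumerate}
Then, for every $\Lambda \ge 1$, one of the sets $S_j^0$ is $(C\Lambda^2\gamma/t,\, e^{-\Lambda})$-splittable.
\end{prop}

We begin by passing to subsets whose errors cannot be improved cheaply. Put $\omega(\delta) = \gamma\delta^{1/3}$, and choose non-empty sets $S_j \subset S_j^0$ to minimise
\begin{equation}\label{eq:pot}
\sum_j\log\frac{|S_j^0|}{|S_j|} + \sum_{j<l}\omega(\delta_{jl}), \qquad\text{where } \delta_{jl} = \err(S_j,S_l).
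\end{equation}
Comparing with the original sets, and using $(b)$, we see that
\begin{equation}\label{eq:range}
|S_j| \ge e^{-\gamma/t^2}|S_j^0| \qquad\text{and}\qquad r^{-10} < \delta_{jl} \le e^{-t^4}.
\end{equation}

\begin{lemma}\label{lem:local}
Let $\delta = \delta_{jl}$. If $A \subset S_j$ and $B \subset S_l$ have relative size at least $\exp(-\delta^{1/2}\gamma)$, then $\err(A,B) > \delta^4$.
\end{lemma}

\begin{proof}
For $x \in S_j$ and $l' \ne j$, let $d_{l'}(x) = 1 - W_i(x,S_{l'})$, where $i$ is the main colour of $(S_j,S_{l'})$. Deleting $x$ cannot decrease~\eqref{eq:pot}, so by the concavity of $\omega$,
$$\sum_{l' \ne j}\omega'(\delta_{jl'})\big(d_{l'}(x) - \delta_{jl'}\big) \le 1.$$
Average this over $x \in A$, and note that the term $l' = l$ is at least $-\delta\omega'(\delta)$. It follows that replacing $S_j$ by $A$ increases $\sum_{l' \ne j,l}\omega(\delta_{jl'})$ by at most $1 + \delta\omega'(\delta)$. The same holds for $B$. So, if $\err(A,B) \le \delta^4$, then making both replacements changes~\eqref{eq:pot} by at most
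$$2\delta^{1/2}\gamma + 2 + 2\delta\omega'(\delta) + \omega(\delta^4) - \omega(\delta) = 2 + \gamma\big(2\delta^{1/2} + \delta^{4/3} - \delta^{1/3}/3\big).$$
This is negative by~\eqref{eq:range}, which is a contradiction.
\end{proof}

Set $K = t^3k$. A \emph{system} is a sequence $\bw = (\bw_1,\ldots,\bw_t)$ with $\bw_j \in S_j^K$. Given a colour with matrix $W$, let $e_j$ be the average of $W$ over pairs of distinct positions of $\bw_j$, and let $e_{jl}$ be its average over pairs consisting of a position of $\bw_j$ and a position of $\bw_l$. Define
$$\Xi(\bw) = \sum_j\frac{e_j}{tp} + \sum_{j<l}\frac{e_{jl}}{t^2\delta_{jl}\,p}.$$
Consider a uniformly random system. At least $r/2$ colours are not the main colour of any pair $(S_j,S_l)$, and the sum of $\E\,\Xi$ over these colours is at most $3r$. We may therefore fix a colour, with matrix $W$, for which $\E\,\Xi \le 6$. In the rest of this section, edges and neighbourhoods refer to this colour.

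Call a random system \emph{symmetric} if its law is invariant under permuting the positions of any one tuple. Its \emph{deficit} is its relative entropy with respect to the uniform system. The following lemma is the main step.

\begin{lemma}\label{lem:system}
There is a symmetric random system with $\E\,\Xi \le 7$ and deficit at most $pK^2/t^5$, such that $e_{jl} = 0$ for all $j \ne l$ with probability one.
\end{lemma}

\begin{proof}
Set $\eps = t^{-3}$ and $\sigma = 1/(10t^2)$. Starting from the uniform system, we treat the pairs $jl$ in increasing order of $\delta_{jl}$. After $a$ pairs have been treated, we will have a symmetric random system with the following properties:
\begin{itemize}
\item $e_{jl} = 0$ for each treated pair;
\item $\E\,\Xi \le 6 + Ca\eps$;
\item the deficit is at most $\delta^{1-a\sigma}pK^2$, where $\delta$ is the error of the last treated pair.
\end{itemize}
Since $a < t^2$, this will prove the lemma, by~\eqref{eq:range}.

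Let $jl$ be the next pair, and put $\delta = \delta_{jl}$, $\eta = \delta^{1-a\sigma}$ and $\Lambda = 4\log(1/\delta)$. The current deficit is at most $\eta pK^2$. Note that $\delta \le \eta \le \delta^{0.9}$ and $\eta pK \ge 1$. Since $\Lambda \ge 4t^4$, we also have $\delta^{-\sigma} \ge e^{\sqrt\Lambda/20}$, which exceeds any fixed power of $\Lambda$. We will replace $\bw_j$ and $\bw_l$ by new tuples.

Apply Lemma~\ref{lem:pin} to the sequence $z_s = (w_{j,s},w_{l,s})$, where $\cG$ consists of the other $t-2$ tuples. Let $\alpha$ and $\beta$ be the laws of $w_{j,s+1}$ and $w_{l,s+1}$ given $\cG_s$. Their relative entropies with respect to $\pi_{S_j}$ and $\pi_{S_l}$ have expectation at most $2\eta pK$. Observe that if $jl'$ has already been treated, then no vertex in the support of $\alpha$ has a neighbour in $\bw_{l'}$, and similarly for $\beta$.

For a measure $\nu$ on $S_l$, let $\Xi(\alpha,\nu)$ be the mean of $\Xi$, with the term $e_{jl}$ omitted, when the entries of $\bw_j$ and $\bw_l$ are sampled independently from $\alpha$ and $\nu$ and the other tuples are fixed. Replacing the tuples by samples from $\alpha$ and $\beta$ does not change the expectation of any term other than $e_j$, $e_l$ and $e_{jl}$. For these three terms we use Lemma~\ref{lem:ent}$(c)$ and the bound $8\eta p$ on the mutual information. We obtain
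$$\E\,\Xi(\alpha,\beta) \le \E\,\Xi + 8\eps \qquad\text{and}\qquad \E\,W(\alpha,\beta) \le 30t^2\eta p.$$
Condition on the event that each of these two variables, and each of the two relative entropies, is at most $1/\eps$ times the bound on its mean. This event has probability at least $1-4\eps$. Then replace $\alpha$ and $\beta$ by their $\eps$-truncations. After doing so we still have $\E\,\Xi(\alpha,\beta) \le \E\,\Xi + C\eps$, and in every outcome
$$\Xi(\alpha,\beta) \le C/\eps, \qquad W(\alpha,\beta) \le q_0, \qquad \alpha \le e^{\tau_0}\pi_{S_j} \qquad\text{and}\qquad \beta \le e^{\tau_0}\pi_{S_l},$$
where $q_0 = Ct^2\eta p/\eps$ and $\tau_0 = C\eta pK/\eps^2$.

Fix such an outcome. Set $q = C'q_0/\eps^3$, for a large absolute constant $C'$, and $M = C_1\Lambda qK/\eps$. Define
$$F(U) = \min_\nu\Big\{ D(\nu\|\beta) + M\,\Xi(\alpha,\nu) + M\eps\,W(\alpha,\nu)/q_0 \Big\},$$
where $\nu$ is supported in $U$. This has the form~\eqref{eq:F}, with $w = M/(tp)$. We will choose random vertices $x_1,\ldots,x_K$ so that the sets $U_i = S_l \setminus \big(N(x_1) \cup \cdots \cup N(x_i)\big)$ satisfy
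\begin{equation}\label{eq:invariant}
F(U_i) \le M\big(\Xi(\alpha,\beta) + \eps + i\eps/K\big).
\end{equation}
This holds for $i = 0$, by taking $\nu = \beta$. The right-hand side is always at most $\tau := CM/\eps$. Since $r^{-11} \le q \le p$ and $K \ge r^{30}$, we have $\tau \ge \max\{wq,1/q\}$. Note also that $\tau + \tau_0 \le \Lambda^C\eta pK$.

Suppose that~\eqref{eq:invariant} holds for some $i < K$, and let $\mu$ be the minimiser for $U_i$. Then $W(\alpha,\mu) \le q_0\tau/(M\eps) \le \eps q$, so the vertices $x$ with $W(x,\mu) > q$ have $\alpha$-measure at most $\eps$. We claim that, among the remaining vertices, those with
$$F\big(U_i \setminus N(x)\big) > F(U_i) + C_1\Lambda q$$
also have $\alpha$-measure at most $\eps$. If not, then condition $\alpha$ on them and apply Lemmas~\ref{lem:step} and~\ref{lem:sets}. We obtain subsets of $S_j$ and $S_l$ with error at most $e^{-\Lambda} = \delta^4$, at cost at most $\Lambda^C\eta pK \le \delta^{1/2}\gamma$. This contradicts Lemma~\ref{lem:local}. We may therefore sample $x_{i+1}$ from $\alpha$ conditioned on a set of measure at least $1-2\eps$ on which~\eqref{eq:invariant} is maintained, because $C_1\Lambda q = M\eps/K$.

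Let $\nu$ be the minimiser for $U_K$. Replace $\bw_j$ by $(x_1,\ldots,x_K)$, and $\bw_l$ by $K$ independent samples from $\nu$. Now $e_{jl} = 0$, and the pairs treated earlier still have no edges. By~\eqref{eq:invariant} we have $\Xi(\alpha,\nu) \le \Xi(\alpha,\beta) + 2\eps$. Each $x_i$ has conditional law at most $\alpha/(1-2\eps)$, so $\E\,\Xi$ has increased by at most $C\eps$ in total.

To bound the new deficit, recall that $\nu \le e^{2\tau}\beta$. The conditional law of the two new tuples is thus at most $e^{CK(\tau+\tau_0)}$ times the uniform law. By Lemma~\ref{lem:ent}$(b)$ and the chain rule, the deficit is at most
$$2\eta pK^2 + 3 + CK(\tau+\tau_0) \le \delta^{-\sigma}\eta pK^2,$$
as required. Finally, permute each tuple uniformly at random. This restores symmetry, leaves $\Xi$ and each $e_{jl}$ unchanged, and does not increase the deficit.
\end{proof}

We now replace the tuples by independent sets, one at a time. These sets are much smaller than the tuples, so they reveal little about the tuples that remain.

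\begin{proof}[Proof of Proposition~\ref{prop:add}]
Suppose that none of the sets is splittable. Take the system given by Lemma~\ref{lem:system}, and put $m = \lceil 4k/t\rceil$. We will define random sets $I_1,\ldots,I_t$ in turn, each either empty or an independent set of size $m$.

Given $I_1,\ldots,I_{j-1}$, let $\cG = (I_1,\ldots,I_{j-1},\bw_{j+1},\ldots,\bw_t)$. The entropy of $(I_1,\ldots,I_{j-1})$ is at most $6k\log n \le 6pK^2/t^5$. We may therefore apply Lemma~\ref{lem:pin} to $\bw_j$ with $H = 7pK^2/t^5$. Let $\nu_j$ be the resulting conditional law. If the support of $\nu_j$ contains an independent set of size $m$, let $I_j$ be the first such set in some fixed order, and otherwise let $I_j = \emptyset$. The measure $\nu_j$ is unchanged by permuting the positions of a later tuple, so the exchangeability needed at later steps is preserved.

By induction on $j$, no vertex in the support of $\nu_j$ has a neighbour in $I_1 \cup \cdots \cup I_{j-1}$ or in a later tuple. Hence the sets $I_j$ are disjoint, and their union is independent.

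Since $\E\,\Xi \le 7$, at least half of the indices $j$ satisfy $\E e_j \le 14p$. For such an index, Lemmas~\ref{lem:pin} and~\ref{lem:ent}$(c)$ give
$$\E\,D(\nu_j\|\pi_{S_j}) \le 14\gamma/t^2 \qquad\text{and}\qquad \E\,W(\nu_j,\nu_j) \le 30p.$$
So, with probability at least $1/2$, the $\frac12$-truncation $\beta$ of $\nu_j$ satisfies $\beta \le e^{\gamma/t}\pi_{S_j}$ and $W(\beta,\beta) \le 480p$. In this event $|I_j| = m$. Indeed, otherwise Corollary~\ref{cor:dense}, Lemma~\ref{lem:sets} and~\eqref{eq:range} would show that $S_j^0$ is $(C\Lambda^2\gamma/t,e^{-\Lambda})$-splittable. It follows that $\E|I_1 \cup \cdots \cup I_t| \ge tm/4 \ge k$, which is a contradiction.
\end{proof}

\section{The proof}\label{sec:proof}

We keep the notation and assumptions of Section~\ref{sec:adding}. The first two lemmas allow us to turn splits into families of sets with small pairwise errors, and back again.

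\begin{lemma}\label{lem:build}
Let $t = 2^a$ and $\rho \ge 1$, and let $\mathcal B$ be a family of non-empty sets. Suppose that every $S \subset U$ with $|S| \ge e^{-2a\rho}|U|$ is $(\rho,\delta)$-splittable and contains a member of $\mathcal B$. Then there exist subsets $S_1,\ldots,S_t \in \mathcal B$ of $U$ with pairwise errors at most $2t\delta$.
\end{lemma}

\begin{proof}
We use induction on $a$, the case $a = 0$ being trivial. Split $U$ into $A$ and $B$, with main colour $i$. At least half of the vertices $x \in A$ satisfy $1 - W_i(x,B) \le 2\delta$, and we find $S_1,\ldots,S_{t/2}$ among them by induction. At least half of the vertices $y \in B$ then satisfy $\sum_{j \le t/2}\big(1 - W_i(S_j,y)\big) \le 2t\delta$, and we find the remaining sets among these.
\end{proof}

\begin{lemma}\label{lem:precise}
Let $1 \le T \le r^{1/3}$ and $\Lambda \ge 1$. Suppose that $S_1,\ldots,S_T \subset S$ have size at least $e^{-\rho}|S| \ge r^2$ and pairwise errors at most $1/T$. Then $S$ is $(\rho + C\Lambda^2\gamma/T,\, e^{-\Lambda})$-splittable.
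\end{lemma}

\begin{proof}
Let $\beta$ be the average of the measures $\pi_{S_j}$, so $\beta \le e^\rho\pi_S$. At least $r/2$ colours are not the main colour of any pair, and the sum of $W_i(\beta,\beta)$ over these colours is at most $3/T$. Hence one of them has $W_i(\beta,\beta) \le 6p/T$. Now apply Corollary~\ref{cor:dense}, with $m = k$, and Lemma~\ref{lem:sets}.
\end{proof}

We can now find a very accurate split at a cost that is small compared with $\log n$.

\begin{prop}\label{prop:split}
There is an absolute constant $L_0$ such that if $\log n = L\gamma$ with $L \ge L_0$, then every set $U_0$ of at least $\sqrt n$ vertices is $(\sqrt L\gamma,\, r^{-10})$-splittable.
\end{prop}

\begin{proof}
Suppose that $U_0$ is not. Lemma~\ref{lem:precise} with $T = 1$ then shows that $L \le C\log^4r$. Set $N = e^{-\sqrt L\gamma/2}|U_0| \ge e^{2\gamma}$, and note that
\begin{equation}\label{eq:nosplit}
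\err(A,B) > r^{-10} \qquad \text{for all } A,B \subset U_0 \text{ of size at least } e^{-\gamma}N.
\end{equation}
Let $t_0$ be a power of two with $L \le t_0 < 2L$. For a large absolute constant $C_2$, define
$$\rho_{t_0} = C_2\gamma\log^2t_0 \qquad\text{and}\qquad \rho_t = \frac{C_2\gamma\log^2t}{t} \quad\text{for } t = 2t_0,4t_0,\ldots$$
Call $U \subset U_0$ \emph{$t$-good} if each of its subsets of size at least $N$ is $(\rho_t,t^{-21})$-splittable. By Lemma~\ref{lem:precise} with $T = 1$, the set $U_0$ is $t_0$-good. Put $\kappa_t = C_3\rho_t\log^2t$, where $C_3$ is another large absolute constant.

\begin{claim}
Suppose that $t \le r^{1/30}$, and that $U$ is $t$-good with $|U| \ge e^{2\kappa_t}N$. Then $U$ is $(\kappa_t,e^{-3t^4})$-splittable, and it contains a $2t$-good set of size at least $e^{-\kappa_t}|U|$.
\end{claim}

\begin{proof}[Proof of claim]
Let $S \subset U$ with $|S| \ge e^{\kappa_t}N$, and set $T = t^{10}$. By Lemma~\ref{lem:build}, $S$ has $T$ subsets of relative size at least $e^{-C\rho_t\log t}$ with pairwise errors at most $1/T$. Lemma~\ref{lem:precise}, with $\Lambda = 3t^4$, then shows that $S$ is $(\rho',e^{-3t^4})$-splittable, where $\rho' = C\rho_t\log t$. In particular, the first assertion holds.

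Suppose that the second fails. Let $\mathcal B$ be the family of sets of size at least $N$ that are not $(\rho_{2t},(2t)^{-21})$-splittable. Then every subset of $U$ of size at least $e^{-\kappa_t}|U|$ contains a member of $\mathcal B$, and is $(\rho',e^{-3t^4})$-splittable. Since $\kappa_t \ge 2\rho'\log_2t$, Lemma~\ref{lem:build} gives $t$ members of $\mathcal B$ inside $U$ with pairwise errors at most $2te^{-3t^4} \le e^{-2t^4}$. By~\eqref{eq:nosplit}, we may apply Proposition~\ref{prop:add} to them with $\Lambda = 21\log(2t)$. As $C_2$ is large, this contradicts the definition of $\mathcal B$.
\end{proof}

Summing over $t = t_0,2t_0,4t_0,\ldots$, we have
$$\sum_t\kappa_t \le C\gamma\log^4L \le \sqrt L\gamma/10.$$
We may therefore apply the claim repeatedly, starting from $U_0$, up to and including the first value with $t \ge \log r$. This value is at most $C\log^4r \le r^{1/30}$. At that point the first assertion of the claim contradicts~\eqref{eq:nosplit}.
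\end{proof}

It remains to carry out the induction described in Section~\ref{sec:strategy}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f(r,k) = \log\big(R_{r,r-1}(k) - 1\big)$. We will show by induction on $k$ that, for a large absolute constant $C_4$ and all $r,k \ge 2$,
\begin{equation}\label{eq:induction}
\sqrt{f(r,k)} \le C_4\sqrt{k/r} + 2r^{15}.
\end{equation}
This implies the theorem. Merging all but one of the colours shows that $R_{r,r-1}(k)$ is at most the two-colour Ramsey number, which is at most $4^k$ by~\cite{ESz35}. Hence~\eqref{eq:induction} holds if $k \le r^{30}$, and also if $r$ is bounded. We may therefore work in the setting of Section~\ref{sec:adding}, with $n = R_{r,r-1}(k) - 1$. Write $\log n = L\gamma$, and note that we may assume that $L \ge \max\{L_0,400\}$.

Let $\ind_i(U)$ be the independence number of colour $i$ on $U$, and let $\Sigma(U) = \sum_i\ind_i(U)$. We claim that every set $U$ with $|U| \ge \sqrt n$ has a subset $U'$ with
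\begin{equation}\label{eq:halve}
|U'| \ge e^{-2\sqrt L\gamma}|U| \qquad\text{and}\qquad \Sigma(U') \le \Sigma(U)/2 + k.
\end{equation}
To see this, let $A,B \subset U$ be given by Proposition~\ref{prop:split}, with main colour $i_0$. Call $(x,y) \in A \times B$ \emph{bad} if $x = y$ or if $xy$ does not have colour $i_0$. The proportion of bad pairs is at most $2r^{-10}$. So the set $A'$ of vertices of $A$ that lie in at most $4r^{-10}|B|$ bad pairs has size at least $|A|/2$.

Choose a maximum independent set in $A'$ for each colour, and let $I$ be the union of these sets, so that $|I| \le rk$. At least half of the vertices of $B$ form at most $8r^{-9}k$ bad pairs with $I$, and $I$ has at most $e^\gamma$ subsets of size at most $8r^{-9}k$. Hence there are sets $B' \subset B$ and $I^* \subset I$, with $|B'| \ge e^{-\gamma}|B|/2$ and $|I^*| \le k/r$, such that $(I \setminus I^*) \times B'$ contains no bad pair. Consequently
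$$\ind_i(A') + \ind_i(B') \le \ind_i(U) + k/r$$
for every $i \ne i_0$. Thus $\Sigma(A') + \Sigma(B') \le \Sigma(U) + 2k$, and one of $A'$ and $B'$ satisfies~\eqref{eq:halve}.

Applying~\eqref{eq:halve} five times, we obtain a set $U$ with
$$|U| \ge e^{-10\sqrt L\gamma}n \qquad\text{and}\qquad \Sigma(U) \le rk/32 + 2k \le rk/20.$$
At least $r' = \lceil r/2\rceil$ colours have independence number less than $k' = \lfloor k/10\rfloor + 1$ on $U$. Keep $r'$ of them, and give one of these colours to all other edges. This does not increase their independence numbers, so
$$\log n - 10\sqrt{\gamma\log n} \le \log|U| \le f(r',k').$$
Since $k'/r' \le \gamma/4$, the induction hypothesis now gives
$$\sqrt{\log n} \le \sqrt{f(r',k')} + 10\sqrt\gamma \le (C_4/2 + 10)\sqrt\gamma + 2r^{15},$$
which proves~\eqref{eq:induction}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:several}]
For the lower bound, partition the colours into $\lfloor r/j\rfloor \ge 2$ classes of size at least $j$, and apply Theorem~\ref{thm:main} to the colouring by classes. For the upper bound, colour uniformly at random. The expected number of $k$-sets that miss at least $j$ colours is at most $n^k2^r(1-j/r)^{\binom k2}$, which is less than $1$ if $k \ge 5(r/j)\log n$ and $n$ is large.
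\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:main} shows that the logarithm in the upper bound of~\cite{CFHMSV} is unnecessary when $s = r-1$. It is natural to expect the same throughout the range $s \ge r/2$, which would mean that the construction of~\cite{ACMMM} is optimal up to the constant in the exponent.

\begin{conj}\label{conj:general}
There exists a constant $C > 0$ such that
$$R_{r,s}(k) \le \exp\bigg(\frac{Ck(r-s)^2}{r}\bigg)$$
whenever $r/2 \le s < r$ and $k$ is sufficiently large in terms of $r$.
\end{conj}

Our proof does not give this, even for $s = r-2$. The results of Sections~\ref{sec:cover} and~\ref{sec:dense} concern a single matrix or graph, and so are available for every $s$. In Sections~\ref{sec:adding} and~\ref{sec:proof}, however, we used the fact that if one label fills a pair of sets, then all other labels are very sparse between them. This can fail as soon as each edge lacks two colours.

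It would also be interesting to know how far the condition on $k$ in Theorem~\ref{thm:main} can be relaxed. The trivial bound $R_{r,r-1}(k) \ge k$ shows only that $k$ must be at least of order $r\log r$.

\end{document}
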